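\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\W{\mathcal{W}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\kappa{\varkappa}

\begin{document}

\title[Treves Conjecture]{The Treves Conjecture for Sums of Squares:
a Proof in the Plane and Counterexamples in All Higher Dimensions}
\author{Claude}
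\date{Autonomous unpublished manuscript}

\begin{abstract}
Treves conjectured that a sum of squares of real analytic vector fields
satisfying H\"ormander's condition is analytic hypoelliptic exactly when
its Poisson strata are symplectic. We prove that this is true in two
variables and false in every dimension $n\ge3$.

For $n\ge 3$ we give an operator with a single symplectic stratum whose
optimal Gevrey index is larger than one. For $n\ge4$ we also disprove the
necessary part of the conjecture, by means of an analytic hypoelliptic
operator with a non symplectic stratum. A further analytic hypoelliptic
example has a smooth characteristic manifold containing a Treves curve.
The necessary part in dimension three is left open.
\end{abstract}
\maketitle

\section{Introduction}

We study the real analyticity of the solutions of
\begin{equation}\label{eq:P}
P(x,D)u=\sum_{j=1}^N X_j(x,D)^2u=f
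\end{equation}
in an open set $\Omega\subset\R^n$. Here $D=-i\partial$, and the $X_j$ are
vector fields with real valued analytic coefficients. We always assume
H\"ormander's condition:
\begin{itemize}
\item[(H)] the fields and their iterated commutators span the tangent
space at every point.
\end{itemize}
Then $P$ is $C^\infty$ hypoelliptic, \cite{H67}. It is called analytic
hypoelliptic if, for \emph{every} open $U\subset\Omega$ and every
distribution $u$ in $U$, $Pu\in C^\omega(U)$ implies $u\in C^\omega(U)$.
Hypoellipticity in the Gevrey class $G^s$ is defined in the same way.

In 1972 Baouendi and Goulaouic, \cite{BG}, showed that (H) does not imply
analytic hypoellipticity, and M\'etivier, \cite{M81b}, later found an
example in two variables. In the positive direction, Treves, \cite{T78},
and Tartakoff, \cite{Ta}, proved analytic hypoellipticity when the
characteristic set $\Char(P)$ is a symplectic manifold on which the
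principal symbol vanishes exactly to second order. In \cite{T78} Treves
also conjectured that analytic hypoellipticity fails whenever $\Char(P)$
is a manifold containing a curve symplectically orthogonal to
$T\Char(P)$ at each of its points. Such a curve is called a Treves curve.

In 1996 Treves proposed a complete characterization, \cite{T99}; see also
\cite{BTr}. One stratifies the variety $\Char(P)$ into conic analytic
manifolds, so that a stratum meeting the closure of another one lies in
its boundary. One then subdivides until two quantities are constant on
each stratum. The first is the rank of the symplectic form. The second is
the \emph{depth}, i.e.\ the length of the shortest non vanishing Poisson
bracket of the symbols $X_j(x,\xi)$. The result is the Poisson
stratification.

\begin{conjecture}[Treves, \cite{T99}]\label{conj}
$P$ is analytic hypoelliptic if and only if all its Poisson strata are
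symplectic.
\end{conjecture}

Albano, Bove and Mughetti, \cite{ABM}, disproved the sufficient part in
four variables. For $1<r<p<q$ their operator
\[
D_1^2+D_2^2+x_1^{2(r-1)}(D_3^2+D_4^2)+x_2^{2(p-1)}D_3^2+x_2^{2(q-1)}D_4^2
\]
has a single symplectic stratum, and its optimal Gevrey index $s_0>1$ is
given by
\begin{equation}\label{eq:s0}
\frac1{s_0}=\frac1r+\frac{r-1}{r}\,\frac{p-1}{q-1}.
\end{equation}
Another example in four variables is in \cite{BM2}. To our knowledge the
following three questions have remained open.

The first is the sufficient part in three variables. Bove and Mughetti,
\cite{BMmon}, \cite{BMsurvey}, proposed candidate counterexamples and
proved Gevrey regularity for them, but not its optimality.

The second is the conjecture in the plane. For two vector fields Christ,
\cite{C96}, proved that a geometric condition is sufficient, and that it
is necessary for generic pairs and in various special cases. For Gevrey
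regularity of particular planar operators see \cite{BM24}, \cite{Ch} and
\cite{BM26}.

The third is the necessary part in higher dimension. Hanges, \cite{Ha},
found that closed Treves curves are compatible with analytic
hypoellipticity in the sense of germs; see also \cite{BDT}, \cite{BTa}.
His operator is not analytic hypoelliptic in the sense above, so it agrees
with the conjecture.

In this paper we settle the first two questions, and the third for
$n\ge4$. Our example in three variables is of the type proposed by Bove
and Mughetti; the new point is the optimality, which we derive from
Harnack's inequality. In the plane we follow Christ in reducing the
problem to a nonlinear eigenvalue problem and in studying a Wronskian of
finite order. We show, by an arithmetic argument, that eigenvalues always
exist, and we give a construction of approximate solutions that works for
eigenvalues of any multiplicity. The counterexamples to the necessary part
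are related to Hanges' observation. Their Hamilton leaves are bounded and
each lies in a single cotangent fiber, so that no leaf can carry a
singularity from one point of $\Omega$ to another.

The paper is organized as follows. Section 2 contains the statements.
Section 3 treats the counterexample to the sufficient part and Section 4
those to the necessary part. Sections 5 and 6 prove the conjecture in the
plane. Two lemmas on ordinary differential equations are proved in
Appendix A, and the main technical lemma of Section 6 in Appendix B.

\section{Statement of the Results}

The variables dual to $x,x',y,t$ are denoted by $\xi,\xi',\eta,\tau$.

Let $n\ge3$, let $1<r\le p<q$ be integers and let
$(x,y,t)\in\R^{n-2}\times\R\times\R$. Set
\begin{equation}\label{eq:P1}
P_1=\sum_{j=1}^{n-2}\bigl(D_{x_j}^2+x_j^{2(r-1)}D_t^2\bigr)
+D_y^2+(y^{p-1}tD_t)^2+y^{2(q-1)}D_t^2 .
\end{equation}
Then $\Char(P_1)=\{x=\xi=0,\ y=\eta=0,\ \tau\ne0\}$ is symplectic. All
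brackets of length less than $r$ vanish on it, while
$\ad_{\xi_1}^{r-1}(x_1^{r-1}\tau)=(r-1)!\,\tau$. Thus, apart from the sign
of $\tau$, there is a single stratum.

\begin{theorem}\label{th:1}
Let $s_0$ be given by \eqref{eq:s0}. Then $P_1$ is $G^s$ hypoelliptic for
$s\ge s_0$. Near the origin there is a function $u$ such that $P_1u$ is
analytic and $u$ is not $G^s$ at the origin for any $s<s_0$.
\end{theorem}

Next let $n\ge4$ and $(x,x',y,t)\in\R^2\times\R^{n-4}\times\R\times\R$. Set
\begin{multline}\label{eq:P2}
P_2=(D_{x_1}-|x|^2x_2D_t)^2+(D_{x_2}+|x|^2x_1D_t)^2
+(|x|^2D_y-x_1^2D_t)^2\\
+(y|x|^2D_t)^2+|D_{x'}|^2+|x'|^2(D_y^2+D_t^2).
\end{multline}
Call the first four fields $X_1,\dots,X_4$. Condition (H) holds, since
$\ad_{X_1}^2X_3=2(\eta-\tau)$ and $\ad_{X_2}^2X_3=2\eta$. On $\Char(P_2)$
we have $x'=\xi'=0$. Omitting these equations,
$\Char(P_2)=\Sigma_1\cup\Sigma_2$, where
\begin{align*}
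\Sigma_1&=\{x=\xi=0,\ (\eta,\tau)\ne0\},\\
\Sigma_2&=\{x\ne0,\ y=0,\ \xi=\tau|x|^2(x_2,-x_1),\
\eta=\tau x_1^2/|x|^2,\ \tau\ne0\}.
\end{align*}
Both are symplectic manifolds of dimension four. For $\Sigma_2$ this holds
because $dt+|x|^2(x_2dx_1-x_1dx_2)$ is a contact form where $x\neq 0$. The
singular locus of $\Char(P_2)$ is
\[
\Sigma_1\cap\overline{\Sigma}_2
=\{x=\xi=0,\ y=0,\ \tau\neq0,\ 0\le\eta/\tau\le1\}.
\]
It has dimension three, and no four dimensional stratum can meet it. Hence
there is a stratum of dimension three, which cannot be symplectic. Its
Hamilton leaves are segments in the $\eta$ direction.

\begin{theorem}\label{th:2}
$P_2$ is analytic hypoelliptic in $\R^n$.
\end{theorem}

This phenomenon does not depend on the singularities of $\Char(P)$, nor on
the details of the stratification. Identify $\R^2$ with $\C$ and $\R^4$
with $\C^2$, and set
\[
H(\eta,\tau)=\begin{pmatrix}\tau&\eta\\ \bar\eta&\tau\end{pmatrix},
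\qquad \iota y=\begin{pmatrix}y\\0\end{pmatrix}.
\]
We regard $H$ as a real symmetric $4\times4$ matrix, with eigenvalues
$\tau\pm|\eta|$, and $\iota$ as a real $4\times2$ matrix. For
$(x,x',y,t)\in\R^4\times\R^4\times\R^2\times\R$, let $P_3$ be the sum of
the squares of the sixteen fields whose symbols are the components of
$\xi$, $\xi'$ and
\begin{equation}\label{eq:P3}
F=H(\eta,\tau)x-\tau x',\qquad
F'=H(\eta,\tau)x'+\tau|x|^2x-\tau\iota y .
\end{equation}

\begin{theorem}\label{th:3}
$P_3$ satisfies (H). Its characteristic set is an analytic manifold which
contains a Treves curve and on which the principal symbol vanishes exactly
to second order. Nevertheless $P_3$ is analytic hypoelliptic in $\R^{11}$.
\end{theorem}

In the plane, on the other hand, the conjecture holds with no extra
assumption.

\begin{theorem}\label{th:4}
Let $n=2$ and let $P$ in \eqref{eq:P} satisfy (H). If all the Poisson
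strata are symplectic, then $P$ is analytic hypoelliptic. Otherwise the
equation $Pu=0$ has a non analytic solution in some open subset of
$\Omega$.
\end{theorem}

\begin{corollary}
Conjecture \ref{conj} holds in dimension $n$ if and only if $n\le2$. Its
sufficient part fails for every $n\ge3$ and its necessary part fails for
every $n\ge4$. The conjecture of \cite{T78} on Treves curves is false as
well.
\end{corollary}

\begin{remark}\rm
We do not decide the necessary part for $n=3$. Theorems \ref{th:2} and
\ref{th:3} concern local regularity, and make no claim about the
microlocal form of the necessary part. The 2016 preprint version of
\cite{ABM} announces that the conjecture holds for a single symplectic
stratum of dimension two; Theorem \ref{th:1} shows that it does not.
\end{remark}

We shall use the following known facts. Here $WF_s$ is the $G^s$ wave
front set and $WF_a=WF_1$.
\begin{itemize}
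\item[(F1)] $WF_s(u)\subset WF_s(Pu)\cup\Char(P)$. If
$\|D_t^ku\|_{L^2}\le C^{k+1}k!^s$ for all $k$ in an open set, then
$WF_s(u)\subset\{\tau=0\}$ there. See \cite[Chapter 8]{Hbook}.
\item[(F2)] Suppose that, near a point $\rho$, $\Char(P)$ is a symplectic
analytic manifold on which $\sum X_j(x,\xi)^2$ vanishes exactly to second
order. Then $\rho\notin WF_a(Pu)$ implies $\rho\notin WF_a(u)$. See
\cite{T78}, \cite{Ta}, \cite{M81a}, \cite{Sj}.
\item[(F3)] Write $\|Xv\|^2=\sum\|X_jv\|^2$. Suppose that
$|\xi_1|\le C\sum|X_j(x,\xi)|$ over a compact set, and let $Q$ be an open
subset that is thin enough in the $x_1$ direction. By Poincar\'e's
inequality,
\begin{equation}\label{eq:coer}
\|v\|^2+\|Xv\|^2\le C\re\langle Pv,v\rangle,\qquad v\in C_0^\infty(Q).
\end{equation}
\end{itemize}

\section{Proof of Theorem \ref{th:1}}

Set
\[
\beta=\frac{r-1}{r(q-1)}<\frac1r,\qquad
\theta=\frac1{s_0}=\frac1r+\beta(p-1).
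\]

\noindent\textbf{Optimality.}
We look for $u$ in the form
\begin{equation}\label{eq:u}
u(x,y,t)=\int_\R e^{ite^\sigma}w(x,y,\sigma)\,d\sigma ,
\end{equation}
with $(x,y)$ in the ball $B=\{|x|^2+y^2<1/4\}$. Since
$tD_te^{ite^\sigma}=D_\sigma e^{ite^\sigma}$, the operator acting on $w$ is
\[
\widehat P=-\Delta_x-\partial_y^2-y^{2(p-1)}\partial_\sigma^2
+e^{2\sigma}\Bigl(\sum_jx_j^{2(r-1)}+y^{2(q-1)}\Bigr).
\]
This operator obeys the maximum principle.

Fix $g\in C_0^\infty(\R)$, $g\not\equiv0$, with
$0\le g(\sigma)\le1/\cosh\sigma$. For $0<\epsilon\le1/4$ solve the
elliptic problem $(\widehat P-\epsilon\partial_\sigma^2)w_\epsilon=g$ in
$B\times\{|\sigma|<1/\epsilon\}$ with zero boundary values. The function
$\bar w=(2-y^2)/\cosh\sigma$ satisfies
$(\widehat P-\epsilon\partial_\sigma^2)\bar w\ge1/\cosh\sigma$, so that
$0\le w_\epsilon\le\bar w$. A weak limit gives $w$ with
\[
\widehat Pw=g,\qquad 0\le w\le2/\cosh\sigma\qquad\text{in }B\times\R.
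\]
Where $y>0$ the operator is elliptic. There $w$ is smooth and, by the
strong maximum principle, positive. As $w$ is integrable, \eqref{eq:u}
gives
\[
P_1u=\int e^{ite^\sigma}g(\sigma)\,d\sigma
\]
in the sense of distributions. The right hand side is entire, and in
particular $u$ is smooth.

We bound $\omega(\sigma)=w(0,e^{-\beta\sigma},\sigma)$ from below. Let
$\rho=e^{\sigma_0}$ be large and set
\[
x=\rho^{-1/r}\tilde x,\qquad y=\rho^{-\beta}+\rho^{-1/r}\tilde y,\qquad
\sigma=\sigma_0+\rho^{-\theta}\tilde\sigma .
\]
On the ball $|(\tilde x,\tilde y,\tilde\sigma)|<8$ we have $g=0$ and
$y=\rho^{-\beta}(1+o(1))$. Since $\beta(q-1)=1-1/r$, the operator
$\rho^{-2/r}\widehat P$ is there uniformly elliptic, in divergence form,
with a uniformly bounded potential. Harnack's inequality gives
$w\ge c\,\omega(\sigma_0)$ on the ball of radius $2$, with $c>0$
independent of $\rho$.

In particular $\omega(\sigma)\ge c\,\omega(\sigma_0)$ for
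$0\le\sigma-\sigma_0\le e^{-\theta\sigma_0}$. A step of length
$e^{-\theta\sigma_0}$ increases $e^{\theta\sigma}$ by at least $\theta$.
Hence $\omega(\sigma)\ge\exp(-Ce^{\theta\sigma})$ for large $\sigma$.

For $y>0$, the smooth function $u(x,y,\cdot)$ is the Fourier transform of
a positive measure. Its derivatives at $0$ therefore give the moments of
that measure, and
\[
D_t^ku(0,\rho^{-\beta},0)=\int e^{k\sigma}w(0,\rho^{-\beta},\sigma)\,d\sigma
\ge c\,\rho^{k-\theta}e^{-C\rho^\theta}.
\]
With $\rho=k^{s_0}$ this is at least $c_1^{k+1}k^{s_0k}$ for large $k$.
Since $\rho^{-\beta}\to0$, $u$ is not $G^s$ at the origin if $s<s_0$.

\medskip\noindent\textbf{Regularity.}
Results of this kind are in \cite{BMmon}; we include a short proof. Let
$s\ge s_0$ and $P_1u=f\in G^s$ near $(0,0,t_0)$. Off the $t$ axis $P_1$ is
elliptic. After multiplying by a $G^s$ cutoff in $(x,y)$, we may assume
that $u$ is supported in $|x|,|y|<1$ and that $f\in G^s$ for
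$|t-t_0|\le\epsilon<1$.

Put $W=(\sum x_j^{2(r-1)}+y^{2(p-1)})^{1/2}$. By scaling,
$D_{x_1}^2+x_1^{2(r-1)}\tau^2\ge c|\tau|^{2/r}$. By Young's inequality,
$|y|^{p-1}|\tau|^\theta\le|\tau|^{1/r}+|y|^{q-1}|\tau|$. So, if $\Pi$ is
the projection onto the frequencies $|\tau|\le\Lambda$, with
$\Lambda\ge1$,
\begin{equation}\label{eq:high}
\|(1-\Pi)Wv\|\le C\Lambda^{-\theta}\|Xv\|,\qquad v\in C_0^\infty .
\end{equation}

For $0<d<\epsilon$ let $B_k(d)$ be the $L^2$ norm of $WD_t^ku$ on
$|t-t_0|<\epsilon-d$. Let $k\ge1$ and $d'=d(1-\frac1{2k})$. Choose
$0\le\phi(t)\le1$ equal to $1$ on this set, supported in
$|t-t_0|<\epsilon-d'$, with $|\phi'|\le Ck/d$.

The function $v=D_t^ku$ solves $\sum(X_j+c_j)^2v=D_t^kf$, where
$c_j=-iky^{p-1}$ for the field $y^{p-1}tD_t$ and $c_j=0$ for the others.
The functions $c_j$, $X_j^*-X_j$ and $X_j\phi$ are all $O(Wk/d)$. Pairing
the equation with $\phi^2v$ and using Poincar\'e's inequality, we get
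\begin{equation}\label{eq:cacc}
\|\phi v\|+\|X(\phi v)\|\le C(k/d)B_k(d')+C\|D_t^kf\| .
\end{equation}
Moreover $\phi v=D_t(\phi D_t^{k-1}u)-(D_t\phi)D_t^{k-1}u$, so that
\[
\|\Pi W\phi v\|\le(\Lambda+Ck/d)B_{k-1}(d').
\]
Take $\Lambda=(Kk/d)^s$ with $K\ge1$. By \eqref{eq:high} and
\eqref{eq:cacc},
\[
B_k(d)\le \frac CK B_k(d')+C_K(k/d)^sB_{k-1}(d')+C\|D_t^kf\|.
\]
The numbers $M_k=\sup_dd^{sk}B_k(d)$ are finite, and $(d/d')^{k}\le2$. For
a fixed large $K$ we obtain $M_k\le Ck^sM_{k-1}+C^{k+1}k!^s$, whence
$M_k\le C_1^{k+1}k!^s$. Now \eqref{eq:cacc} and (F1) show that $u\in G^s$
near $(0,0,t_0)$. \qed

\section{Proof of Theorems \ref{th:2} and \ref{th:3}}

Our tool is a version of the parameter trick used for parabolic equations
(see \cite{An}), in which the deformation need only be Lipschitz.

Let $U\subset\R^a$ and $I\subset\R^b$ be bounded convex open sets, let
$K\subset U$ be compact and let $I'\Subset I$ be open. The points of
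$Q=U\times I$ are written $z=(x,t)$.

\begin{lemma}\label{lem:def}
Let $P$ be defined near $\overline Q$ and satisfy \eqref{eq:coer}. Let
$s\mapsto\Psi_s\in\Lip(Q;\C^{a+b})$ be holomorphic near $0\in\C$ and real
valued for real $s$, with $\Psi_0=\mathrm{id}$. Assume that
\begin{itemize}
\item[i)] $\Psi_s(x,t)=(x,t)$ for $t$ outside a fixed compact subset of
$I$, and $\Psi_s(x,t)=(x,t+se_1)$ for $t\in I'$;
\item[ii)] the symbols
$X_j^s(z,\zeta)=X_j(\Psi_s(z),{}^t\Psi_s'(z)^{-1}\zeta)$ satisfy
$|X_j^s(z,\zeta)|\le C\sum_i|X_i(z,\zeta)|$ for a.e.\ $z$, all real
$\zeta$ and all small complex $s$.
\end{itemize}
Suppose that $Pu$ is analytic near $\overline Q$ and that $u$ is analytic
near $(\overline U\setminus K)\times\overline I$. Then
$\|D_{t_1}^ku\|_{L^2(U\times I')}\le C^{k+1}k!$ for all $k$.
\end{lemma}

\begin{proof}
Let $Y_j=iX_j(z,D)$, $Y_j^s=iX_j^s(z,D)$, $d_j=\operatorname{div}Y_j$ and
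$J_s=\det\Psi_s'$. Set
\[
a_s(w,v)=\sum_j\int_QY_j^sw\,
\bigl(Y_j^s\bar v+(d_j\circ\Psi_s)\bar v\bigr)J_s\,dz .
\]
Let $\mathcal H$ be the completion of $C_0^\infty(Q)$ for the norm
$(\|v\|^2+\|Xv\|^2)^{1/2}$. By ii) the forms $a_s$ are uniformly bounded
on $\mathcal H$. They are holomorphic in $s$ on test functions, hence
holomorphic in norm. Since $a_0$ is coercive, the associated operators
$\mathcal H\to\mathcal H^*$ have inverses depending holomorphically on
small $s$.

For small real $s$ the map $\Psi_s$ is bi-Lipschitz. Put
$u_s=u\circ\Psi_s$ and $f=Pu$. A change of variables gives
\[
a_s(u_s,v)=\ell_s(v):=\int_Q(f\circ\Psi_s)\bar vJ_s\,dz,
\qquad v\in C_0^\infty(Q).
\]
Take $\chi\in C_0^\infty(U)$ equal to $1$ near $K$. By our assumptions,
$\ell_s\in\mathcal H^*$ and $g_s=\chi u+(1-\chi)u_s\in\Lip(Q)$ extend
holomorphically to small complex $s$.

For real $s$, the function $u_s-g_s=\chi(u_s-u)$ is Lipschitz with compact
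support in $Q$. It therefore belongs to $\mathcal H$, and it solves
$a_s(u_s-g_s,\cdot)=\ell_s-a_s(g_s,\cdot)$. Hence
$s\mapsto u_s\in L^2(Q)$ extends holomorphically. On $U\times I'$ we have
$u_s=u(x,t+se_1)$, and Cauchy's inequalities conclude the proof.
\end{proof}

From now on $\phi\in C_0^\infty(I)$ is real and equal to $1$ on $I'$. A
first consequence is a result of Grushin's type, cf.\ \cite{Gr}.

\begin{corollary}\label{cor:gr}
Let $P$ satisfy (H) near $(0,t_0)\in\R^a\times\R^b$, and let $W(x)\ge0$ be
positive for $x\ne0$. Assume that the coefficients of $D_t$ in the $X_j$
are $O(W(x))$ for real $x$ and complex $t$ near $(0,t_0)$, and that
$|\xi|+W(x)|\tau|\le C\sum|X_j|$ at real points. Then $P$ is analytic
hypoelliptic near $(0,t_0)$.
\end{corollary}

\begin{proof}
We have $\Char(P)\subset\{x=\xi=0\}$. Apply Lemma \ref{lem:def} with
$K=\{0\}$ and $\Psi_s=(x,t+s\phi(t)e_i)$, for $i=1,\dots,b$, and use (F1).
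\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Let $P_2u=f$ be analytic in an open set. Where $x'\neq0$ the operator is
elliptic. Where $x\ne0$, (F2) applies to $\Sigma_2$. At the points with
$x=0$, $x'=0$, $y\ne0$, Corollary \ref{cor:gr} applies with
$W=|x|^2+|x'|$ and with $(y,t)$ in the role of $t$. Hence $u$ is analytic
off the $t$ axis.

Near a point of the axis we use Lemma \ref{lem:def}, with $K=\{0\}$ and
\[
\Psi_s(x,x',y,t)=(\mu^{1/4}x,\ x',\ \mu y,\ t+s\phi(t)),\qquad
\mu=1+s\phi'(t).
\]
The map ${}^t\Psi_s'^{-1}$ sends $(\xi,\xi',\eta,\tau)$ to
\[
\Bigl(\mu^{-1/4}\xi,\ \xi',\ \mu^{-1}\eta,\
\mu^{-1}\bigl(\tau-\tfrac{\mu'}{\mu}g\bigr)\Bigr),
\qquad g=\tfrac14x\cdot\xi+y\eta .
\]
Thus each $X_j^s$ equals a power of $\mu$ times $X_j$, plus $O(W|g|)$. Now
\[
x\cdot\xi=x_1X_1+x_2X_2,\qquad |x|^2|y\eta|\le|yX_3|+|X_4|,
\]
and the $x_j'\eta$ are among the symbols of the fields. So ii) holds, and
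$\|D_t^ku\|\le C^{k+1}k!$ locally.

It follows that $\tilde u=\sum_k(it')^k\partial_t^ku/k!$ converges locally
in $L^2$ for small real $t'$. It is holomorphic in $t+it'$, so
$(D_t^2+D_{t'}^2)\tilde u=0$. Since $P_2$ commutes with $D_t$,
\[
\bigl(P_2+(|x|^4+|x'|^2)(D_t^2+D_{t'}^2)\bigr)\tilde u=f(x,x',y,t+it').
\]
The operator on the left is a sum of squares in $n+1$ variables. It
satisfies the assumptions of Corollary \ref{cor:gr}, with the same $W$ and
with $(y,t,t')$ in the role of $t$, also at $y=0$. Hence $\tilde u$ is
analytic, and so is $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
Write $z=(x,x')$. The brackets of $\xi$ with $F$ are the entries of $H$,
so (H) holds.

\smallskip\noindent\textbf{The characteristic manifold.}
On $\Char(P_3)$ we have $(\eta,\tau)\ne0$. Consider
\[
\mathcal J=\frac{\partial(F,F')}{\partial z}
=\begin{pmatrix}H&-\tau\\ \tau G&H\end{pmatrix},
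\qquad G=|x|^2+2x\,{}^tx .
\]
If $\tau=0$, this matrix is invertible. If $\tau\ne0$, it is singular
exactly when $H^2+\tau^2G$ is, that is, when $x=0$ and $|\eta|=|\tau|$. So
on $\Char(P_3)$ it is invertible off
\[
S=\{z=0,\ y=0,\ \xi=\xi'=0,\ |\eta|=|\tau|\ne0\}.
\]
Off $S$ the matrix of the Poisson brackets of the sixteen symbols is thus
invertible. There their differentials are independent and $\Char(P_3)$ is
symplectic.

On $S$ we have $dF=Hdx-\tau dx'$ and $dF'=Hdx'-\tau\iota\,dy$. A relation
$a\cdot dF+b\cdot dF'=0$ means that $Ha=0$, $Hb=\tau a$ and
${}^t\iota b=0$. As $H$ is symmetric, $a=0$ and $b\in\ker H$. But
$\ker H=\C\,(\eta,-\tau)$ is mapped isomorphically onto $\R^2$ by
${}^t\iota$, so $b=0$. The differentials are therefore independent on all
of $\Char(P_3)$.

For $b\in\ker H$ we have $b\cdot dF'=-\tau({}^t\iota b)\cdot dy$ on $S$.
Hence $dy=0$ on the tangent space of $\Char(P_3)$ at the points of $S$.
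This says that the circle $S\cap\{t=0,\tau=1\}$ is a Treves curve.

\smallskip\noindent\textbf{A Radon transform.}
Let $P_3u$ be analytic in an open set. By (F2), $WF_a(u)\subset S$. So $u$
is analytic off the $t$ axis, and by translation in $t$ it suffices to
consider the origin.

Let $\epsilon$ be small, and let $\chi\in C_0^\infty(\{|y|<\epsilon\})$
equal $1$ near $0$. Take $v\in C_0^\infty(\R^{11})$ equal to $\chi(y)u$
for $|z|<2\epsilon$, $|t|<5\epsilon$. Define
\[
\mathcal Rv(z,w,t)=\int v(z,y,t-w\cdot y)\,dy,\qquad w\in\R^2 .
\]
We work near the closure of $U\times I$, where
$U=\{|z|<\epsilon,\ |w|<3\}$ and $I=\{|t|<\epsilon\}$.

Where $y\ne0$ the integrand is a function of $y$ times an analytic
function, so the covectors in its $WF_a$ have only $dy$ components. Over
$y=0$ they lie over $z=0$ and have the form
$(\eta-\tau w)\cdot dy+\tau dt$, with $|\eta|=|\tau|\neq0$. Only covectors
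with vanishing $dy$ component survive the integration,
\cite[Section 8.5]{Hbook}. Therefore
\begin{equation}\label{eq:WFR}
WF_a(\mathcal Rv)\subset\{z=0,\ |w|=1,\ \tau\ne0\}.
\end{equation}

We have $\mathcal RD_{y_j}=w_jD_t\mathcal R$ and
$\mathcal R\,y_jD_t=-D_{w_j}\mathcal R$. Hence
$\mathcal RP_3=\widetilde P\mathcal R$, where $\widetilde P$ is the sum of
the squares of the components of $D_z$ and of
$\Phi(z,w)D_t+(0,\iota D_w)$. Here
\[
\Phi(z,w)=\bigl(H_wx-x',\ H_wx'+(x\cdot x)x\bigr),\qquad H_w=H(w,1).
\]
The function $\widetilde P\mathcal Rv=\mathcal RP_3v$ is analytic. Indeed,
in the relevant region $P_3v$ is a sum of derivatives of $\chi(y)$, each
multiplied by a function analytic near its support.

\smallskip\noindent\textbf{The deformation.}
We construct $Z_\mu\in\Lip(U;\C^8)$, holomorphic for $\mu$ near $1$ and
real for real $\mu$, such that
\begin{equation}\label{eq:Z}
Z_1(z,w)=z,\qquad \Phi(Z_\mu(z,w),w)=\mu\Phi(z,w).
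\end{equation}
Consider the compact set of pairs $(B,e)$, where $B$ is a symmetric matrix
with $0\le B\le1$ and $e$ is a unit vector. The equation
\[
\kappa-\mu^2\,e\cdot(1+(\kappa-1)B)^{-2}e=0
\]
holds at $\kappa=\mu=1$, where its $\kappa$ derivative is
$1+2e\cdot Be\ge1$. It thus defines a function $\kappa(\mu,B,e)$, analytic
near this compact set for $\mu$ near $1$. For $x\ne0$ put $e=x/|x|$,
$B=|x|^2(H_w^2+|x|^2)^{-1}$, and $Z_\mu=(\tilde x,\tilde x')$ with
\[
\tilde x=\mu(1+(\kappa-1)B)^{-1}x,\qquad
\tilde x'=H_w\tilde x-\mu(H_wx-x').
\]
Then $\tilde x\cdot\tilde x=\kappa|x|^2$ and
$(H_w^2+\kappa|x|^2)\tilde x=\mu(H_w^2+|x|^2)x$. This gives \eqref{eq:Z}.

To check the Lipschitz property, write $B=\re(1+iY)^{-1}$ with
$Y=H_w/|x|$. Both $(1+iY)^{-1}$ and $Y(1+iY)^{-1}$ have norm at most $1$,
so $|\nabla B|+|\nabla e|\le C/|x|$. Hence $\tilde x=O(|x|)$ has a bounded
gradient, uniformly in $\mu$, and $Z_\mu$ extends across $x=0$ as
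required.

Now take $\Psi_s=(Z_\mu(z,w),w,t+s\phi(t))$ with $\mu=1+s\phi'(t)$. Let
$(\zeta,\omega,\tau)$ be dual to $(z,w,t)$. The map ${}^t\Psi_s'^{-1}$
sends it to $(0,\omega,\tau/\mu)+O(|\zeta|)$. So \eqref{eq:Z} gives ii) in
Lemma \ref{lem:def} for $\widetilde P$. We apply the lemma with
$K=\{z=0,|w|=1\}$. Together with \eqref{eq:WFR} and (F1), it shows that
$\mathcal Rv$ is analytic in $U\times I$.

\smallskip\noindent\textbf{Conclusion.}
Write $v=v_1+v_2$, where $\hat v_1$ is the restriction of $\hat v$ to
$|\eta|<2|\tau|$. The substitution $\eta=\tau w$ in Fourier's inversion
formula gives
\[
v_1(z,y,t)=(2\pi)^{-2}\int_{|w|<2}(D_t^2\mathcal Rv)(z,w,t+w\cdot y)\,dw,
\]
which is analytic near the origin. The support of $\hat v_2$ lies in the
closed cone $|\eta|\ge2|\tau|$, and hence so does $WF_a(v_2)$,
\cite[Lemma 8.4.17]{Hbook}. This cone does not meet $S$, so $u$ is
analytic near the origin.
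\end{proof}

\section{Proof of Theorem \ref{th:4}}

\noindent\textbf{A normal form.}
Consider a point of $\Omega\subset\R^2$ where $P$ is not elliptic. By (H)
one of the fields, say $X_1$, does not vanish there. In suitable analytic
coordinates centered at the point,
\[
X_j=a_j(x,y)D_x+b_j(x,y)D_y,\qquad a_1=1,\quad b_1=0,\quad b_j(0,0)=0 .
\]
Put $B=\sum b_j^2$. By induction, the coefficient of $\eta$ in a bracket
of length $\ell$ lies in the ideal generated by the $\partial_x^ib_j$ with
$i<\ell$. In $\ad_{X_1}^iX_j$ this coefficient is $\partial_x^ib_j$. So
the depth at a characteristic point over $(x_0,y_0)$ is
\begin{equation}\label{eq:depth}
1+\tfrac12\ord_{x_0}B(\cdot,y_0).
\end{equation}
In particular $B(\cdot,0)$ vanishes at $0$ to a finite order $2k\geq2$. By
the Weierstrass preparation theorem,
\begin{equation}\label{eq:weier}
B=e(x,y)\Bigl(x^{2k}+\sum_{i=2}^{2k}\beta_i(y)x^{2k-i}\Bigr),
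\qquad e>0,\quad\beta_i(0)=0 .
\end{equation}
Here we have removed the term with $i=1$ by the change of variable
$x\mapsto x+\beta_1(y)/2k$, which affects neither $X_1$ nor the functions
$b_j$. Call the point \emph{regular} if all the $\beta_i$ vanish
identically.

Near a regular point each $b_j$ is divisible by $x^k$. There
$\Char(P)=\{x=\xi=0\}$ is symplectic and of constant depth, and $P$ is
analytic hypoelliptic by Corollary \ref{cor:gr} with $W=|x|^k$. (This case
is known; see \cite{C96}, \cite{CH}.)

Conversely, suppose that the stratum through $(0,0;0,1)$ is symplectic. It
is conic and contained in $\{\xi=0\}$, so it has dimension two and is
locally of the form $\{\xi=0,\ x=\gamma(y)\}$. By \eqref{eq:depth}, the
polynomial in \eqref{eq:weier} equals $(x-\gamma(y))^{2k}$. Hence
$\gamma=0$ and the point is regular.

Thus all strata are symplectic if and only if all non elliptic points are
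regular. Theorem \ref{th:4} is reduced to the following statement.

\begin{proposition}\label{prop:main}
If the origin is not regular, then $Pu=0$ has a solution near the origin
which is not analytic at the origin.
\end{proposition}

\noindent\textbf{The model operator.}
Assume from now on that the origin is not regular. Give $x$ the weight $1$
and $y$ the weight $\kappa=\max_i(i/\ord_0\beta_i)>0$. The part $B_0$ of
$B$ of lowest weight has weight $2k$ and depends on $y$. The polynomial
$B_0(\cdot,1)$ has degree $2k$, has no term in $x^{2k-1}$ and is not a
monomial. Hence it has no zero of order $2k$.

Real squares cannot cancel, so each $b_j$ contains only monomials of
weight at least $k$. Let $b_j^0$ be its part of weight $k$. Then
$B_0=\sum(b_j^0)^2$. Some $b_j^0$ depends on $y$, so $\kappa\le k$. Set
\[
m=k+1,\qquad\delta=\kappa/m\in\,]0,1[\,.
\]
For $z,\zeta\in\C$ define the ordinary differential operator
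\begin{equation}\label{eq:L}
L(z,\zeta)=\sum_j\bigl(a_j(0)D_x+\zeta b_j^0(x,z)\bigr)^2
=\alpha\bigl[(D_x+\zeta b)^2+\zeta^2V\bigr],
\end{equation}
where
\[
\alpha=\sum a_j(0)^2,\qquad b=\alpha^{-1}\sum a_j(0)b_j^0,\qquad
V=\alpha^{-1}B_0-b^2 .
\]
Since $a_1=1$ and $b_1=0$, the Cauchy--Schwarz inequality gives
$\alpha^{-2}B_0\le V\le\alpha^{-1}B_0$ on $\R^2$. So $V(\cdot,1)$ and
$B_0(\cdot,1)$ have the same real zeros, with the same multiplicities.

\begin{proposition}\label{prop:eig}
There exist $w_0\in\C$, with $\im w_0<0$, and a solution $\psi\not\equiv0$
of $\psi''=V(\cdot,w_0)\psi$ such that, for some $c>0$,
\begin{equation}\label{eq:decay}
|\psi(x)|+|\psi'(x)|\le Ce^{-c|x|^m},\qquad x\in\R.
\end{equation}
\end{proposition}

The proof compares two values of a transmission coefficient. Let $q\ge0$
be a nonconstant real polynomial. Up to a factor, $\psi''=q\psi$ has one
nonzero solution bounded at $-\infty$, and we may take $\psi,\psi'>0$.
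Where $q\ne0$ put
\begin{equation}\label{eq:A}
A=\tfrac12e^{-S}(q^{1/4}\psi+q^{-1/4}\psi'),\qquad S(x)=\int_0^x\sqrt q ,
\end{equation}
and define $\T(q)=A(+\infty)/A(-\infty)$. This number does not change when
$q$ is replaced by $\rho^2q(\rho x)$, $\rho>0$. The next two lemmas are
proved in Appendix A.

\begin{lemma}\label{lem:T}
The limits $A(\pm\infty)$ exist and are positive. For $c>0$ and every
integer $l\ge2$ we have $\T(cx^{2l-2})=1/\sin\frac{\pi}{2l}$. If the real
zeros of $q$ have orders $2m_1-2,\dots,2m_J-2$, with $J\ge0$, then
\[
\lim_{\lambda\to+\infty}\T(\lambda^2q)
=\prod_{j=1}^J\Bigl(\sin\frac\pi{2m_j}\Bigr)^{-1}.
\]
\end{lemma}

\begin{lemma}\label{lem:W}
Let $V(x,z)$ be a real polynomial with $V(x,0)=x^{2k}$, $V(x,1)\ge0$ and
$V(\rho x,\rho^\kappa z)=\rho^{2k}V(x,z)$ for $\rho>0$. There is an entire
function $\W$ of finite order with the following properties. If
$\W(z)=0$, then $\psi''=V(\cdot,z)\psi$ has a nonzero solution satisfying
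\eqref{eq:decay}. Moreover $\W(0)=2\T(x^{2k})$ and, for some real
$c_1,c_2$,
\[
\W(z)=2\T\bigl(z^{2m/\kappa}V(\cdot,1)\bigr)
\exp\bigl(z^{m/\kappa}(c_1+c_2\log z)\bigr),\qquad z>0 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:eig}]
After a dilation in $x$ we may assume that $V(x,0)=x^{2k}$. Call $z$ an
eigenvalue if $\psi''=V(\cdot,z)\psi$ has a nonzero solution satisfying
\eqref{eq:decay}. Eigenvalues are not real, since $V\geq0$ on $\R^2$, and
they come in conjugate pairs. So it is enough to find one.

Suppose there is none. Then $\W=e^{p}$ for a polynomial $p$, by Hadamard's
theorem. For $z>0$,
\[
\log\frac{\T(z^{2m/\kappa}V(\cdot,1))}{\T(x^{2k})}
=\re\bigl(p(z)-p(0)\bigr)-z^{m/\kappa}(c_1+c_2\log z).
\]
By Lemma \ref{lem:T} the left hand side has a finite limit as
$z\to+\infty$. The right hand side is a linear combination of functions
$z^a$ and $z^a\log z$ with $a>0$, so it must vanish identically. Therefore
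\begin{equation}\label{eq:sines}
\sin\frac\pi{2m}=\prod_{j=1}^J\sin\frac\pi{2m_j},\qquad 2\le m_j<m,
\end{equation}
where the $2m_j-2$ are the orders of the real zeros of $V(\cdot,1)$. This
is impossible if $J=0$ or $J=1$.

Let $v$ be an extension of the $2$-adic valuation to the algebraic
numbers, with $v(2)=1$. For $l\ge2$ and $\omega=e^{i\pi/l}$ we have
$4\sin^2\frac\pi{2l}=(1-\omega)(1-\omega^{-1})$. Here $\omega^{\pm1}$ are
primitive roots of unity of order $2l$. So $v(1-\omega^{\pm1})$ equals
$1/l$ if $l$ is a power of $2$, and $0$ otherwise. Hence
\[
\tfrac12\le-v\Bigl(\sin\frac\pi{2l}\Bigr)\le1,
\]
with equality on the left only for $l=2$. Thus \eqref{eq:sines} forces
$J=2$ and $m_1=m_2=2$, and then $m=3$.

In this remaining case $B_0(\cdot,1)$ is a quartic with two double real
zeros and no cubic term, so the two zeros are opposite. By homogeneity
$V=(x^2-a^2z^l)^2$, where $a\ne0$ and $l=2/\kappa$ is a positive integer.
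Now apply the argument above to the polynomial $(x^2+z)^2$, for which
$J=0$. It has an eigenvalue $z_1$, as is also known from \cite{PR}. Any
solution of $-a^2z^l=z_1$ is then an eigenvalue for $V$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th:4} (Cont'd)}

In this section we prove Proposition \ref{prop:main}. Fix
$0<\varrho\le1/2$ such that the $a_j$, $b_j$ are holomorphic, and
$\sum a_j^2\ne0$, for complex $|x|,|y|\le3\varrho$. Let
$Q=\{|x|<\varrho_1,\ |y|<\varrho\}\subset\R^2$, with $\varrho_1$ small. We
argue by contradiction and assume that
\begin{equation}\label{eq:hyp}
\text{every $u\in L^2(Q)$ with $Pu=0$ is analytic near the origin.}
\end{equation}

\noindent\textbf{An a priori estimate.}
Under \eqref{eq:hyp}, a source of frequency about $\lambda$ has almost no
effect at the frequency $M\lambda$.

\begin{lemma}\label{lem:apriori}
There are $M\ge3$, $\varrho_2>0$ and, for $\lambda\ge1$, functions
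$0\le\psi_\lambda\le1$ in $C_0^\infty(\{|y|<\varrho_2\})$, equal to $1$
for $|y|\le\varrho_2/2$, with the following property. Let $Pu=f_1+f_2$ in
$Q$, where $f_1$ is holomorphic in $y$ for $|y|<2\varrho$, and suppose
that
\[
\|u\|_{L^2(Q)}+\int_{|x|<\varrho_1}\sup_{|y|<2\varrho}|f_1|\,dx
\le e^{3\lambda},\qquad \|f_2\|_{L^2(Q)}\le1 .
\]
Then
\[
\Bigl\|\int e^{-iM\lambda y}\psi_\lambda(y)u(\cdot,y)\,dy
\Bigr\|_{L^2(|x|<\varrho_2)}\le C\bigl(\|f_2\|_{L^2(Q)}+e^{-\lambda}\bigr).
\]
\end{lemma}

\begin{proof}
The solutions of $Pu_0=0$ form a closed subspace of $L^2(Q)$. By
\eqref{eq:hyp} and Baire's theorem, there are $C$ and $\varrho_2$ such
that all of them satisfy
\[
\|D_y^\ell u_0\|_{L^2(|x|,|y|<\varrho_2)}
\le C^{\ell+1}\ell!\,\|u_0\|_{L^2(Q)},\qquad \ell\ge0 .
\]

By (F3) and the Lax--Milgram lemma we can solve $Pu_2=f_2$ in $Q$ with
$\|u_2\|\le C\|f_2\|$. Next we solve $Pu_1=f_1$ with zero Cauchy data on
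the non characteristic line $x=0$. We use Ovsyannikov's form of the
Cauchy--Kovalevskaya theorem, i.e.\ Picard iteration for
$(u_1,\partial_xu_1,\partial_yu_1)$ in a scale of spaces of bounded
holomorphic functions of $y$. This requires only integrability of $f_1$ in
$x$. If $\varrho_1$ is small, depending only on $P$, it gives $u_1$
holomorphic in $y$ and bounded by $Ce^{3\lambda}$ for $|x|<\varrho_1$,
$|y|<3\varrho/2$.

Apply the first estimate to $u_0=u-u_1-u_2$, and Cauchy's inequalities to
$u_1$. We get
\[
\|D_y^\ell(u-u_2)\|_{L^2(|x|,|y|<\varrho_2)}
\le C^{\ell+1}\ell!\,e^{3\lambda},\qquad\ell\ge0.
\]
Let $\ell=\lceil\lambda\rceil$, and let $\psi_\lambda$ be an Ehrenpreis
cutoff, with $|\psi_\lambda^{(j)}|\le(C\ell)^j$ for $j\le\ell$. After
$\ell$ integrations by parts, the contribution of $u-u_2$ is at most
$C(C/M)^\ell e^{3\lambda}$, with $C$ independent of $M$. It remains to
choose $M$ large.
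\end{proof}

We fix this $M$, set $J=[1,M+2]$, and construct functions that violate the
lemma.

\medskip\noindent\textbf{The inverse of the model.}
For $\epsilon_0\ge0$ let
\[
H_0=L^2\bigl(\R,e^{2\epsilon_0\langle x\rangle^m}dx\bigr),\qquad
H_2=\{v\mid\langle x\rangle^{(2-i)k}D^iv\in H_0,\ i=0,1,2\}.
\]

\begin{lemma}\label{lem:G}
There are $\epsilon_0>0$, a closed discrete set $E\subset\C$ and a convex
open neighborhood $\U\Subset\{\re\zeta>0\}$ of $J$ such that
\[
G(w,\zeta)=L(w\zeta^{-\delta},\zeta)^{-1}\colon H_0\to H_2
\]
exists and is holomorphic on $(\C\setminus E)\times\U$. The function
$G(\cdot,M)$ has a pole at $w_0$.
\end{lemma}

\begin{proof}
First let $\epsilon_0=0$. By \eqref{eq:L}, $L(0,1)$ is conjugate to a
positive anharmonic oscillator through a factor $e^{icx^m}$, $c\in\R$,
which preserves $H_2$. So it is an isomorphism $H_2\to H_0$. For $\rho>0$,
a dilation in $x$ conjugates $L(z\rho^{-\delta},\rho\zeta)$ to
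$\rho^{2/m}L(z,\zeta)$. Hence $L(0,\zeta)$ is invertible for $\zeta$ in an
open sector around $\R_+$.

The difference $L(z,\zeta)-L(0,\zeta)$ is compact from $H_2$ to $H_0$. By
the analytic Fredholm theorem, the set $E$ of those $w$ for which $L(w,1)$
is not invertible is discrete. Fix $w\notin E$. The points $\zeta$ of the
sector where $L(w\zeta^{-\delta},\zeta)$ is not invertible also form a
discrete set. This set is invariant under positive dilations, so it is
empty.

Take $\U$ relatively compact in the sector. Conjugation by
$e^{\epsilon_0\langle x\rangle^m}$ changes $L(0,\zeta)$ by $O(\epsilon_0)$
in norm. So for small $\epsilon_0>0$ and $\zeta\in\U$, $L(0,\zeta)$ is
invertible between the weighted spaces, and $L(z,\zeta)$ has index zero
there for every $z$. Injectivity is inherited from the unweighted spaces.
This proves the first claim.

Let $\psi$ be as in Proposition \ref{prop:eig}. The function
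$\psi\exp(-i\int_0^xb(\cdot,w_0))$ is annihilated by $L(w_0,1)$. It
satisfies an estimate \eqref{eq:decay}, because the coefficient of $x^k$
in $b$ is real. If $\epsilon_0$ is small, a dilate of it is an element of
$H_2$ in the kernel of $L(w_0M^{-\delta},M)$. As $G(\cdot,M)$ is
meromorphic, it has a pole at $w_0$.
\end{proof}

\noindent\textbf{Rescaling.}
For large $\lambda$ set
\[
x=\lambda^{-1/m}x',\qquad y=\lambda^{-\delta}z,\qquad
h=\lambda^{\delta-1},\qquad N_h=\lfloor1/h\rfloor .
\]
From now on $L$, $H_0$ and $H_2$ refer to the variable $x'$. We have
\[
\lambda^{-2/m}P=\sum_j(a_jD_{x'}+\lambda^{k/m}b_j\,hD_z)^2
=P_\lambda(z,hD_z).
\]
Here $P_\lambda(z,\zeta)$ is a differential operator in $x'$ which is a
quadratic polynomial in $\zeta$, and the powers of $hD_z$ stand on the
right. Let $\chi\in C_0^\infty(]-2,2[)$ equal $1$ on $[-1,1]$, and put
\[
A_h(z,\zeta)=L(z,\zeta)+\chi(\lambda^{\delta/2m}x)
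\bigl(P_\lambda(z,\zeta)-L(z,\zeta)\bigr).
\]
For bounded $\zeta$, this is holomorphic in $|z|\le2\varrho\lambda^\delta$,
with norm at most $\lambda^C$ from $H_2$ to $H_0$.

There is $\epsilon\in\,]0,1]$ such that, for every fixed $R$,
\begin{equation}\label{eq:pert}
\|A_h(z,\zeta)-L(z,\zeta)\|_{H_2\to H_0}\le C_Rh^\epsilon,
\qquad |z|\le R,\ \zeta\in\U .
\end{equation}
Indeed, $b_j-b_j^0$ is a finite sum of analytic multiples of $x^{k+1}$ and
of monomials $x^iy^l$ with $i\le k<i+\kappa l$. So, on the support of the
cutoff, $\lambda^{k/m}b_j-b_j^0(x',z)=O(h^\epsilon\langle x'\rangle^k)$
and $a_j-a_j(0)=O(h^\epsilon)$. The same bounds hold for the first $x'$
derivatives. The terms in which $hD_z$ falls on a coefficient are $O(h)$.

Write $A_h=\sum_\ell z^\ell A_{h,\ell}(\zeta)$. On the Fourier side $z$
becomes $Z=ih\partial_\zeta$, and we define
\[
\A v=\sum_{\ell<N_h}Z^\ell\bigl(A_{h,\ell}(\zeta)v(\zeta)\bigr).
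\]
Let
\[
\sigma(\zeta)=\int_M^\zeta s^{-\delta}ds,\qquad
e_w(\zeta)=e^{-iw\sigma(\zeta)/h},
\]
so that $Ze_w=w\zeta^{-\delta}e_w$. Suppose that $F$ is holomorphic, with
norm at most $1$, in a disc of center $\zeta$ and radius $d$ contained in
$\U$. Cauchy's inequality on the disc of radius $dh\ell$ gives
\begin{equation}\label{eq:cauchy}
\|Z^\ell(e_wF)(\zeta)\|\le K^\ell|e_w(\zeta)|,\qquad 0\le\ell\le N_h,
\end{equation}
where $K$ depends only on $d$ and on a bound for $|w|$. It follows that
\begin{equation}\label{eq:first}
\A\bigl(e_wG(w,\cdot)\bigr)=e_w\bigl(1+r_h(w,\cdot)\bigr),\qquad
\|r_h\|_{H_0\to H_0}=O(h^\epsilon),
\end{equation}
locally uniformly on $(\C\setminus E)\times\U$, with $r_h$ holomorphic. To
see this, note that the part of $\A$ coming from the polynomial $L$ gives
$e_w(1+O(h))$, by Leibniz' rule. By \eqref{eq:pert} with $R=2K$ and
\eqref{eq:cauchy}, the rest is bounded by
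$Ch^\epsilon|e_w|\sum_\ell 2^{-\ell}$.

We need a much smaller remainder than the one in \eqref{eq:first}. The
following lemma is proved in Appendix B. The essential point is that $T$
is arbitrary.

\begin{lemma}\label{lem:key}
Let $\Gamma\subset\C\setminus E$ be a circle, $g\in H_0$ and $T>0$. For
small $h$ and $w\in\Gamma$ there are $H_2$ valued functions $B_w$,
holomorphic in a fixed neighborhood $\U'$ of $J$ and piecewise continuous
in $w$, such that, uniformly in $w$,
\begin{align*}
\|B_w(\zeta)-G(w,\zeta)g\|_{H_2}&\le Ch^{\epsilon/2},&&\zeta\in\U',\\
\|e_w^{-1}\A(e_wB_w)(\zeta)-g\|_{H_0}&\le Ce^{-T/h},&&\zeta\in J .
\end{align*}
\end{lemma}

\noindent\textbf{End of the proof.}
Let $\Gamma$ be a small circle centered at $w_0$, contained in
$\{\im w<0\}$, whose closed disc contains no other point of $E$. Let $l$
be the order of the pole of $G(\cdot,M)$ at $w_0$. Choose $g$ outside the
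kernel of the leading Laurent coefficient $G_{-l}$. Take $C_0$ such that
$|e_w|\le e^{C_0/h}$ on $\Gamma\times J$, and apply Lemma \ref{lem:key}
with $T=C_0+1$. Define
\[
v(\zeta)=\frac1{2\pi i}\int_\Gamma(w-w_0)^{l-1}e_w(\zeta)B_w(\zeta)\,dw .
\]
Since $e_w(M)=1$ and $e_w$ is entire in $w$, we obtain
\begin{equation}\label{eq:v}
v(M)\to G_{-l}g\ne0\ \text{ in }H_2,\qquad
\sup_J\|\A v\|_{H_0}\le Ce^{-1/h}.
\end{equation}

Let $\vartheta$ be an Ehrenpreis cutoff supported in $J$ and equal to $1$
on $[2,M+1]$, with $|Z^\ell\vartheta|\le C^\ell$ for $\ell\le N_h$. By
\eqref{eq:cauchy} and Leibniz' rule,
\begin{equation}\label{eq:Zv}
\|Z^\ell(\zeta^i\vartheta v)(\zeta)\|_{H_2}
\le K_1^{\ell+1}\max_{w\in\Gamma}|e_w(\zeta)|,
\qquad \ell\le N_h,\ i\le2 .
\end{equation}
Using \eqref{eq:pert} with $R=2K_1$, we get
$\|\A(\vartheta v)\|_{H_0}\le C\max_\Gamma|e_w|$ on $J$. For
$\zeta\ge M+1$ this is $O(e^{-c/h})$ with $c>0$, since $\im w<0$ on
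$\Gamma$. Together with \eqref{eq:v}, this gives
\begin{equation}\label{eq:Av}
\|\A(\vartheta v)\|_{H_0}\le
\begin{cases}Ce^{C_0/h}&\text{on }[1,2],\\
Ce^{-c/h}&\text{on }[2,M+2].\end{cases}
\end{equation}

Now set
\[
u=\int e^{iz\zeta/h}\vartheta(\zeta)v(\zeta)\,d\zeta
=\int e^{i\lambda y\zeta}\vartheta(\zeta)v(\zeta)\,d\zeta .
\]
By \eqref{eq:Zv} and integration by parts, for real $z$,
\begin{equation}\label{eq:loc}
(1+|z|^{N_h})\,\|(hD_z)^iu(\cdot,z)\|_{H_2}\le e^{C/h},\qquad i\le2 .
\end{equation}
We claim that, in $L^2(Q)$,
\begin{equation}\label{eq:Pu}
Pu=\lambda^{2/m}\int e^{i\lambda y\zeta}\A(\vartheta v)\,d\zeta
+O(e^{-1/h}).
\end{equation}
The integral equals $\sum_{\ell<N_h}z^\ell A_{h,\ell}(hD_z)u$, so there
are two errors to estimate.

The first is the Taylor remainder of $A_h$. For
$|z|\le\varrho\lambda^\delta$ its coefficients have norm at most
$\lambda^C(|z|/2\varrho\lambda^\delta)^{N_h}$. By \eqref{eq:loc} it
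contributes at most
$\lambda^Ce^{C/h}(2\varrho\lambda^\delta)^{-N_h}$.

The second is $(P_\lambda-A_h)u$. This operator has coefficients
$O(\lambda^C)$ in $Q$, supported where $|x'|^m\ge\lambda^{1-\delta/2}$.
Because of the weight in $H_2$, it contributes at most
$\lambda^Ce^{C/h}\exp(-\epsilon_0\lambda^{1-\delta/2})$. Since
$1/h=\lambda^{1-\delta}$, both errors are $O(e^{-1/h})$, and
\eqref{eq:Pu} follows.

Let $f_1$ be the part of the first term in \eqref{eq:Pu} where
$1\le\zeta\le2$, and let $f_2=Pu-f_1$. Then $f_1$ is entire in $y$. By
\eqref{eq:Av} and \eqref{eq:loc}, and since $1/h=o(\lambda)$, the
assumptions of Lemma \ref{lem:apriori} hold for large $\lambda$, with
$\|f_2\|=O(e^{-c'/h})$ for some $0<c'<1$.

By \eqref{eq:loc}, the integral of $\|u(\cdot,y)\|_{L^2}$ over
$|y|\ge\varrho_2/2$ is $O(e^{-1/h})$. So we may replace $\psi_\lambda$ by
$1$ in the conclusion of the lemma:
\[
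\Bigl\|\int_\R e^{-iM\lambda y}u(\cdot,y)\,dy\Bigr\|_{L^2(|x|<\varrho_2)}
=O\bigl(\exp(-c'\lambda^{1-\delta})\bigr).
\]
But this integral equals $2\pi\lambda^{-1}v(M)(\lambda^{1/m}x)$. By
\eqref{eq:v}, its norm is at least $c\lambda^{-1-1/2m}$. This
contradiction proves Proposition \ref{prop:main}, and with it Theorem
\ref{th:4}. \qed

\setcounter{section}{0}
\renewcommand\thesection{\Alph{section}}
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:T}]
On an interval where $q>0$ put
\[
\rho=\frac{\sqrt q\,\psi-\psi'}{\sqrt q\,\psi+\psi'}\in\,]-1,1[\,,\qquad
g=\frac{q'}{4q},\qquad f=\frac g{2\sqrt q}.
\]
Differentiation gives $(\log A)'=g\rho$ and
$\rho'=g(1-\rho^2)-2\sqrt q\,\rho$. Hence
$(\log A)'=fg(1-\rho^2)-f\rho'$. Integrating by parts,
\begin{equation}\label{eq:logA}
\Bigl|\log\frac{A(b)}{A(a)}\Bigr|
\le|f(a)|+|f(b)|+\int_a^b(|fg|+|f'|)\,dx .
\end{equation}
In particular $\log A$ has finite limits at $\pm\infty$.

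Let $q=x^{2l-2}$ and $\nu=1/2l$. The solution with $A(-\infty)=1$ is given
by
\[
\psi(-x)=(2x/\pi l)^{1/2}K_\nu(x^l/l),\qquad x>0 .
\]
Evaluate the Wronskian of $\psi(-x)$ and $\psi(x)$ at $+\infty$ and at
$0$. Using $K_\nu=\frac{\pi}{2\sin\pi\nu}(I_{-\nu}-I_\nu)$, we find
\[
\T(q)=\psi(0)\psi'(0)
=\frac{\pi}{2l\sin^2(\pi\nu)\,\Gamma(1-\nu)\Gamma(1+\nu)}
=\frac1{\sin\pi\nu}.
\]
The case of $cx^{2l-2}$ follows by dilation.

Now consider $\lambda^2q$. Around each real zero $x_j$ remove the interval
$|x-x_j|<R\lambda^{-1/m_j}$, where $R\geq1$. On each remaining interval
the right hand side of \eqref{eq:logA} is $O(R^{-1}+\lambda^{-1})$.

Near $x_j$ set $x=x_j+\lambda^{-1/m_j}s$. The rescaled potential converges
locally uniformly on $\R$ to $c_js^{2m_j-2}$, with $c_j>0$. Normalize
$\psi$ by $\psi+\partial_s\psi=1$ at $s=0$. Any limit of these solutions
is a nonzero, nonnegative, nondecreasing solution of the limit equation on
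$\R$. It is therefore the solution bounded at $-\infty$. So the ratio of
the values of $A$ at $s=R$ and $s=-R$ converges to the same ratio for
$c_js^{2m_j-2}$. Let first $\lambda\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:W}]
For large $x>0$ expand $\sqrt V=\sum_{i\ge0}d_i(z)x^{k-i}$, with $d_0=1$.
Let $\Phi(x,z)$ be the termwise primitive, with $\log x$ as the primitive
of $1/x$. By the theorem of Hsieh and Sibuya, \cite[Theorem 6.1]{Si}, the
equation $\psi''=V\psi$ has a solution $\psi_+$, entire in $(x,z)$, such
that
\[
\psi_+\sim x^{-k/2}e^{-\Phi},\qquad\psi_+'\sim-x^{k/2}e^{-\Phi},
\qquad x\to+\infty .
\]
The same construction for $V(-x,z)$ gives a solution $\psi_-$ decaying at
$-\infty$. Put $\W=\psi_+\psi_-'-\psi_+'\psi_-$. It is entire, and at its
zeros $\psi_+$ satisfies \eqref{eq:decay}.

To bound $\W$, let $R=C(1+|z|)^{1/\kappa}$ with $C$ large. For $x\ge R$ we
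have $|x^{-2k}V-1|\le1/2$, and
$\int_R^\infty|V^{-1/4}(V^{-1/4})''|\,dx$ is bounded uniformly in $z$. The
Liouville--Green estimates, \cite[Chapter 6]{Ol}, then give
\[
|\psi_+(R)|+|\psi_+'(R)|\le CR^{k/2}|e^{-\Phi(R,z)}|\le\exp(CR^m\log R).
\]
By Gronwall's inequality on $[0,R]$, the Cauchy data of $\psi_+$ at $0$
are at most $\exp(CR^{2k+1})$. The same holds for $\psi_-$, so $\W$ has
finite order.

Let $z\ge0$ and $q=V(\cdot,z)$. For large $x$, the difference $S-\Phi$ is
a real constant $\gamma_+(z)$. Define $\gamma_-(z)$ in the same way from
$V(-x,z)$. For $\psi=\psi_-$ in \eqref{eq:A} we have
$A(-\infty)=e^{\gamma_-}$. Evaluating the Wronskian at $+\infty$,
\[
\W(z)=2e^{\gamma_+}A(+\infty)=2e^{\gamma_++\gamma_-}\T(V(\cdot,z)).
\]
Finally $\gamma_\pm(0)=0$, and homogeneity gives
\[
\gamma_+(\rho^\kappa)=\rho^m\bigl(\gamma_+(1)-d_m(1)\log\rho\bigr),\qquad
\T(V(\cdot,\rho^\kappa))=\T(\rho^{2m}V(\cdot,1)),
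\]
with a similar formula for $\gamma_-$.
\end{proof}

\section{Appendix}

We prove Lemma \ref{lem:key}. The argument uses the classical expansion of
the Cauchy kernel of a convex polygon into exponentials.

Since $\re\sigma'>0$ on the convex set $\U$, we may use $\sigma$ as a
coordinate there. The set $\sigma(J)$ is a real interval. Choose $d>0$ and
a closed rectangle $\Delta_0$ with the following property: every rectangle
$\Delta$ obtained from $\Delta_0$ by a sufficiently small rotation lies in
a fixed compact subset of $\sigma(\U)$ and contains the $d$-neighborhood
of $\sigma(J)$. Let $S_1,\dots,S_4$ be the positively oriented sides of
$\Delta$, and let $\nu_1,\dots,\nu_4\in\C$ be their outer unit normals.
Then
\begin{equation}\label{eq:convex}
\re\bar\nu_j(\sigma-s)\le-\operatorname{dist}(\sigma,\partial\Delta),
\qquad\sigma\in\Delta,\ s\in S_j .
\end{equation}

Put $R=T/d$. Given $w\in\Gamma$, choose the rotation so that the four
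segments $w+i\bar\nu_j[0,R]$ avoid the countable set $E$. The same choice
works for all nearby $w$. So $\Gamma$ is a finite union of closed arcs, on
each of which $\Delta$ is fixed and the segments stay in a compact subset
of $\C\setminus E$. We work on one such arc.

Let $\mathcal B$ be the Banach space of $H_0$ valued functions continuous
on $\Delta$ and holomorphic inside, with the supremum norm. For
$f\in\mathcal B$ and an operator valued function $a$, holomorphic on
$(\C\setminus E)\times\sigma(\U)$, define
\[
\Op(a)f(\sigma)=\sum_{j=1}^4\frac{\bar\nu_j}{2\pi ih}\int_{S_j}\int_0^R
e^{\rho\bar\nu_j(\sigma-s)/h}\,a(w+i\rho\bar\nu_j,\sigma)f(s)\,d\rho\,ds .
\]
This is holomorphic in $\sigma$ near $\Delta$. We need three properties of
it.

First, by \eqref{eq:convex} the exponential has modulus at most $1$ for
$\sigma\in\Delta$. We may estimate the $\rho$ integral directly, or after
one integration by parts. Thus the kernel is bounded by
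$C\|a\|_1(h+|\sigma-s|)^{-1}$, where $\|a\|_1$ is the supremum of
$\|a\|+\|\partial_wa\|$ over the segments and $\Delta$. Hence
\begin{equation}\label{eq:B1}
\sup_\Delta\|\Op(a)f\|\le C\log(1/h)\,\|a\|_1\|f\|_{\mathcal B}.
\end{equation}

Second,
\[
\frac{\bar\nu_j}h\int_0^Re^{\rho\bar\nu_j(\sigma-s)/h}d\rho
=\frac{1-e^{R\bar\nu_j(\sigma-s)/h}}{s-\sigma}.
\]
So Cauchy's formula and \eqref{eq:convex} give
\begin{equation}\label{eq:B2}
\|\Op(1)f(\sigma)-f(\sigma)\|\le Ce^{-T/h}\|f\|_{\mathcal B},
\qquad\sigma\in\sigma(J).
\end{equation}

Third, $e_w\,e^{\rho\bar\nu_j\sigma/h}=e_{w+i\rho\bar\nu_j}$. Applying
\eqref{eq:first} under the integral sign, we get
\begin{equation}\label{eq:B3}
e_w^{-1}\A\bigl(e_w\Op(G)f\bigr)=\Op(1)f+\Op(r_h)f .
\end{equation}

By \eqref{eq:first}, Cauchy's inequality in $w$ and \eqref{eq:B1}, the
norm of $\Op(r_h)$ on $\mathcal B$ is $O(h^\epsilon\log(1/h))$. For small
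$h$ a Neumann series therefore solves
\[
f+\Op(r_h)f=-r_h(w,\cdot)g .
\]
The solution depends continuously on $w$, and
$\|f\|_{\mathcal B}=O(h^\epsilon)$. Set
\[
B_w=G(w,\cdot)g+\Op(G)f .
\]
The first estimate of the lemma follows from \eqref{eq:B1}. By
\eqref{eq:first} and \eqref{eq:B3},
\[
e_w^{-1}\A(e_wB_w)-g=\Op(1)f-f,
\]
so the second one follows from \eqref{eq:B2}. \qed

\end{document}
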